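\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\F}{\mathbb{F}}
\newcommand{\Ag}{\mathcal{A}_g}\newcommand{\m}{\mathfrak{m}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}\DeclareMathOperator{\trdeg}{trdeg}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Sp}{Sp}
\newtheorem{theorem}{Theorem}\numberwithin{theorem}{section}
\newtheorem{corollary}[theorem]{Corollary}\newtheorem{lemma}[theorem]{Lemma}\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Unlikely intersections in characteristic $p$]{Unlikely intersections for families of ordinary abelian varieties in characteristic $p$}
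\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 11G10, 11G18, 14G17; 14K10, 14L05}
\keywords{Zilber--Pink conjecture, Ax--Schanuel theorem, Serre--Tate coordinates, abelian schemes, specialisation}

\begin{abstract}
How often is a member of a family of abelian varieties more special than a count of dimensions allows? We answer this question in characteristic $p$, for families which are ordinary and have full symplectic monodromy. The analogue of the Zilber--Pink conjecture, in Pink's form, holds for all such subvarieties of $\Ag$, in every dimension. The only exceptions are the unavoidable ones, the closed points of a subvariety defined over a finite field. We obtain a similar theorem for linear relations between sections. The proofs rest on an Ax--Schanuel theorem for Serre--Tate coordinates.
\end{abstract}

\maketitle

\section{Introduction}

Let $k=\overline{\F}_p$ and let $K$ be an algebraically closed field containing $k$; the case to keep in mind is $K=\overline{\F_p(t)}$. Let $\Ag$ be the moduli space over $k$ of principally polarised abelian varieties of dimension $g$, with a symplectic level structure of level at least $3$ and prime to $p$. A {\it special subvariety} of $\Ag$ is an irreducible component of the reduction, at a place above $p$, of a subvariety of Hodge type. A subvariety $X$ is not expected to meet a special subvariety of codimension greater than $\dim X$. In characteristic zero, the Zilber--Pink conjecture in Pink's form \cite{pink} predicts that the points where this happens are not Zariski dense, provided $X$ is Hodge generic. We want to know what becomes of this prediction over $K$.

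In characteristic $p$, the part of the complex uniformisation is played by the following two results. We write $T_pA$ for the Tate module formed with the geometric points of $A[p^j]$.

\begin{theorem}\label{ST}
Let $x\in\Ag(k)$ correspond to an ordinary abelian variety $A_x$.
\begin{enumerate}
\item (Serre--Tate, see \cite{katz}) The completion of $\Ag$ at $x$ is canonically a formal torus, with character group $\Sym^2T_pA_x$.
\item (Noot \cite{noot}, see also \cite[\S4]{moonen}) If $Z$ is a special subvariety through $x$, its reduced completion at $x$ is a finite union of formal subtori of dimension $\dim Z$.
\end{enumerate}
\end{theorem}

Over $\mathbb{C}$, the Ax--Schanuel theorem of Mok, Pila and Tsimerman \cite{mpt} controls the atypical intersections of positive dimension \cite{bku}, and the conjecture is known for curves in $\mathcal{A}_2$ which are not defined over $\overline{\Q}$ \cite{bd}. See \cite{bcgt} for recent results on abelian schemes. In characteristic $p$, unlikely intersections were studied by Chatzidakis, Ghioca, Masser and Maurin \cite{cgmm} and by Masser \cite{masser}, and theorems of Ax's type by Kowalski \cite{kow}. The preprint \cite{green} proves Ax--Schanuel theorems in characteristic $p$, together with Masser's conjecture on curves in tori and an analogue for the elliptic $j$-invariant. For Shimura varieties of higher dimension, Chai \cite{chai} began the study of subvarieties which are linear in Serre--Tate coordinates, and Jiang \cite{jiang} proved an analogue of the Andr\'e--Oort conjecture for products of GSpin Shimura varieties. We treat here arbitrary atypical intersections in $\Ag$, for all $g$.

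\begin{definition}
A principally polarised abelian scheme $A\to X$ of relative dimension $g\geq1$, over an irreducible $K$-variety, satisfies condition $(\mathcal{H})$ when its generic fibre is ordinary and, for some prime $\ell\neq p$, the image of the absolute Galois group of $K(X)$ acting on the $\ell$-adic Tate module is Zariski dense in $\Sp_{2g}$. We write $v(A)$ for the transcendence degree {\it over $k$} of the field of moduli of the generic fibre.
\end{definition}

\begin{theorem}\label{ZP}
Let $X\subset\mathcal{A}_{g,K}$ be an irreducible closed subvariety satisfying $(\mathcal{H})$. There is a dense open subset $X^\circ\subset X$ with the following property. If $Z$ is a special subvariety and $Y$ is an irreducible component of $X\cap Z_K$ meeting $X^\circ$, then
\begin{equation}
\codim_XY=\codim_{\Ag}Z,
\end{equation}
unless $X$ is defined over $k$ and $Y$ is a point.

In particular, if $X$ is not defined over $k$, the points of $X$ which lie on a special subvariety of codimension greater than $\dim X$ are not Zariski dense.
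\end{theorem}

The exception is necessary, since every ordinary point of $\Ag(k)$ is special. Our second result compares the fibres of a family with the generic fibre.

\begin{theorem}\label{spec}
Let $A\to X$ satisfy $(\mathcal{H})$, with $v(A)>\dim X$, and let $\sigma_1,\dots,\sigma_m$ be $\Z$-linearly independent sections $(m\geq0)$. There is a dense open subset $X^\circ\subset X$ such that, for every $x\in X^\circ(K)$:
\begin{enumerate}
\item the points $\sigma_1(x),\dots,\sigma_m(x)$ generate a group of rank at least $m-(\dim X)/g$;
\item if $\dim X<g-1$, then $\End(A_x)=\Z$.
\end{enumerate}
\end{theorem}

The inequality $v(A)>\dim X$ holds as soon as the moduli map is generically finite and its image is not defined over $k$. Thus, for such a curve and $g\geq2$, specialisation is injective at all but finitely many points of $X(K)$. No restriction is placed on the degree of the points, or on the powers of $p$ occurring in the relations.

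Both theorems come from a statement about all formal subtori, whether or not they are algebraic. We give it here without sections; the full version is Corollary \ref{full}.

\begin{theorem}\label{tori}
Let $A\to S$ satisfy $(\mathcal{H})$, with $S$ a variety over $k$. There is a smooth dense open subset $S^\circ$ of the ordinary locus of $S$ such that, for every $s\in S^\circ(k)$ and every formal subtorus $\mathfrak{T}$ of the Serre--Tate torus of $A_s$, the inverse image of $\mathfrak{T}$ in the completion of $S$ at $s$ has codimension at least $\min(\codim\mathfrak{T},v(A))$.
\end{theorem}

The same method gives the Ax--Schanuel inequality at an arbitrary ordinary point.

\begin{theorem}\label{AS}
Let $x\in\Ag(k)$ be ordinary, let $\mathfrak{T}$ be a formal subtorus of the completion at $x$, and let $\mathfrak{W}\subset\mathfrak{T}$ be an integral closed formal subscheme of positive dimension. If the Zariski closure $Y$ of $\mathfrak{W}$ in $\Ag$ satisfies $(\mathcal{H})$, then
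\begin{equation}
\dim Y\geq\dim\mathfrak{W}+\codim\mathfrak{T}.
\end{equation}
\end{theorem}

\begin{remark}
Let us state the limits of these results. They say nothing about families contained in the non-ordinary locus, or about characteristic zero. Moreover, genericity is expressed through monodromy. Over $\mathbb{C}$, a subvariety of $\Ag$ of positive dimension has full monodromy exactly when it is Hodge generic. In characteristic $p$ this equivalence belongs to the analogue of the Mumford--Tate conjecture (see \cite{jiang}), which we neither prove nor use.
\end{remark}

\noindent{\bf Examples.} We apply the theorems to the pencils $y^2=f(x)(x-t)$. If such a pencil is generically ordinary, of genus at least $3$, and does not come from a finite field, only finitely many of its Jacobians have extra endomorphisms (Proposition \ref{ex1}). We also show that, for $p$ odd and $g\geq6$, the curves of genus $g$ which have a completely decomposable Jacobian and are not defined over $k$ are not Zariski dense in their moduli space (Proposition \ref{ex2}).

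\smallskip

\noindent{\bf Plan.} Sections \ref{kummer} and \ref{serretate} collect what we need from Kummer theory and from Serre--Tate theory. Section \ref{key} contains the transcendence statement, Lemma \ref{keylemma}. In Section \ref{proofs} we combine it with monodromy and prove the four theorems. The examples occupy the last section.

\section{Kummer theory}\label{kummer}

\subsection{Taylor expansions}

Let $E$ be a field of characteristic $p$ with a finite $p$-basis $x_1,\dots,x_n$. Write $E[[h]]=E[[h_1,\dots,h_n]]$, with maximal ideal $\m$. There is a unique ring homomorphism
$$\theta:E\to E[[h]],\qquad \theta(c)\equiv c\bmod\m,\qquad\theta(x_i)=x_i+h_i,$$
the Taylor expansion by Hasse derivatives. We recall two standard properties. First,
\begin{equation}\label{const}
\theta(c)\equiv c\bmod\m^{p^j}\iff c\in E^{p^j}.
\end{equation}
Secondly, let $E'\supset E$ be another such field, with Taylor expansion $\theta':E'\to E'[[z]]$. Then
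\begin{equation}\label{chain}
\theta'|_E=\psi\circ\theta,\qquad\text{where }\psi:E'[[h]]\to E'[[z]],\quad \psi(h_i)=\theta'(x_i)-x_i.
\end{equation}
Indeed, the two sides agree on the $x_i$, and they agree on $E^{p^j}$ modulo $(z)^{p^j}$.

We call {\it $p$-adic unit} of $E$ an element $u=(u^{(j)})_j$ of the $\Z_p$-module
$$\widehat{E}^\times=\varprojlim_j E^\times/E^{\times p^j}=\varprojlim_jH^1_{\rm fppf}(E,\mu_{p^j}).$$
Its {\it expansion} is the series $U=\lim_j\theta(u^{(j)})/u^{(j)}\in1+\m$. The map $u\mapsto U$ is $\Z_p$-linear, and it is injective by (\ref{const}); in particular $\widehat E^\times$ is torsion free. By (\ref{chain}), the image of $u$ in $\widehat{E'}^\times$ has expansion $\psi(U)$. Since Hasse derivatives are iterative, we have in $E[[h,h']]$
\begin{equation}\label{cocycle}
U(h+h')=U(h)\,U^\theta(h'),
\end{equation}
where $U^\theta$ is obtained by applying $\theta$ to the coefficients of $U$.

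\subsection{Specialisation}

From now on $S$ is a smooth irreducible variety of dimension $n$ over $k$. We denote by $F$ its function field, by $\overline F$ an algebraic closure and by $\Omega\subset\overline F$ the separable closure. We fix a separating transcendence basis $x_1,\dots,x_n$ of $F$; it is a $p$-basis of $\Omega$. Let $\widetilde S$ be the normalisation of $S$ in the maximal subextension of $\Omega$ unramified over $S$.

A {\it $p$-adic unit on $\widetilde S$} is an element $u$ of $\varprojlim H^1_{\rm fppf}(\widetilde S,\mu_{p^j})$. It gives a $p$-adic unit of $\Omega$, which determines it because $\widetilde S$ is normal, and hence an expansion $U\in\Omega[[h]]$. For $s\in\widetilde S(k)$, let $(R_s,\m_s)$ be the completed local ring of $S$ at the image of $s$. By restriction, $u$ also gives an element
$$u_s\in\varprojlim_jR_s^\times/R_s^{\times p^j}=1+\m_s.$$

The two are related as follows. Fix $j$. On a dense open subset of a finite \'etale cover of $S$, the $x_i$ are \'etale coordinates and the $j$-th torsor is given by an invertible function $u^{(j)}$. For $s$ above this open subset we have $u_s\equiv u^{(j)}/u^{(j)}(s)$ modulo $\m_s^{p^j}$. In other words, modulo $\m_s^{p^j}$, {\it we get $u_s$ by evaluating the coefficients of $U$ at $s$ and putting $h_i=x_i-x_i(s)$}.

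The next lemma is the source of all the uniformity in this paper. The compactness of $\Z_p$ plays in it the role of logical compactness in Zilber's work on tori \cite{zilber}.

\begin{lemma}\label{uniform}
Let $M$ be a free $\Z_p$-module of finite rank, let $\mu\mapsto u(\mu)$ be a linear map from $M$ to the $p$-adic units on $\widetilde S$, and let $r\geq1$. Suppose that the ideal $(U(\mu_1)-1,\dots,U(\mu_r)-1)$ of $\Omega[[h]]$ has height $r$ whenever $\mu_1,\dots,\mu_r$ are linearly independent. Then there is a dense open subset $S^\circ\subset S$ such that $(u_s(\mu_1)-1,\dots,u_s(\mu_r)-1)$ has height $r$ in $R_s$, for all $s$ above $S^\circ$ and all linearly independent $\mu_1,\dots,\mu_r$.
\end{lemma}

\begin{proof}
Up to radical, these ideals depend only on the $\Q_p$-span of the $\mu_i$. We may therefore restrict to the compact set of $r$-tuples which are independent modulo $p$.

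Fix such a tuple. As $k$ is infinite, there are linear forms $\ell_1,\dots,\ell_{n-r}$ in $h$, with coefficients in $k$, which complete the $U(\mu_i)-1$ to a system of parameters. So, for some $N$,
\begin{equation}\label{nak}
\m^N\subset(U(\mu_1)-1,\dots,U(\mu_r)-1,\ell_1,\dots,\ell_{n-r})+\m^{N+1}.
\end{equation}
Choose $j$ with $p^j>N$. The inclusion (\ref{nak}) is expressed by finitely many identities between finitely many elements of $\Omega$. It therefore specialises to the same inclusion in $R_s$, for all $s$ above a dense open subset of $S$. The specialised inclusion depends only on the $\mu_i$ modulo $p^j$, and by Nakayama's lemma it implies that the $u_s(\mu_i)-1$ are part of a system of parameters.

Thus one open subset of $S$ serves for a whole neighbourhood of our tuple. Finitely many such neighbourhoods cover the set of tuples.
\end{proof}

\section{Serre--Tate theory}\label{serretate}

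\subsection{The coordinates}

Let $A\to S$ be a principally polarised abelian scheme with ordinary fibres, and let $\sigma_1,\dots,\sigma_m$ be sections. For $a\in\Z^m$ put $\sigma_a=\sum a_i\sigma_i$. We use the global form of the Serre--Tate coordinates, as in Chai \cite{chai}, for the $1$-motive $[\Z^m\to A]$. Its group of $p^j$-torsion is
$$G_j=\{(P,a)\in A\times\Z^m: p^jP=\sigma_a\}\big/\{(\sigma_a,p^ja):a\in\Z^m\}.$$
This is an extension of $(\Z/p^j)^m$ by $A[p^j]$, with connected part $A[p^j]^0$. The transition maps are $(P,a)\mapsto(pP,a)$. Put $T=T_p(A_{\overline F})$ and $T^\sharp=\varprojlim G_j(\overline F)$, so that
$$0\longrightarrow T\longrightarrow T^\sharp\longrightarrow\Z_p^m\longrightarrow0 .$$

An element $b\in T^\sharp$ gives a section of the \'etale group $G_j/A[p^j]^0$ over $\widetilde S$, and the inverse image of this section in $G_j$ is a torsor under $A[p^j]^0$. The Weil pairing identifies $T/p^jT$ with the character group of $A[p^j]^0$. Pushing out the torsors by $c\in T$, we obtain a $p$-adic unit $q(b,c)$ on $\widetilde S$. This construction is bilinear, Galois equivariant and compatible with base change. For a field $E$ between $\Omega$ and $\overline F$, we see from the definition that
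\begin{equation}\label{rational}
q(b,c)=1\text{ in }\widehat E^\times\text{ for all }c\in T\iff b\in\varprojlim G_j(E).
\end{equation}

Over a power series ring with algebraically closed residue field, the $q(b,c)$ with $b,c\in T$ are, up to inversion, the usual Serre--Tate coordinates. By \cite[Theorem 2.1]{katz} they are symmetric in $b,c$, they determine the deformation, and they satisfy $q(fb,c)=q(b,f^\dagger c)$ for every endomorphism $f$ of the deformation, where $\dagger$ is the Rosati involution.

Symmetry at all closed points implies symmetry of the expansions in $\Omega[[h]]$. Hence $q$ is a linear map on the free module
$$M=(T^\sharp\otimes T)\big/\langle b\otimes c-c\otimes b:\ b,c\in T\rangle,$$
which fits in an exact sequence of Galois modules
$$0\longrightarrow\Sym^2T\longrightarrow M\longrightarrow\Z_p^m\otimes T\longrightarrow0.$$

\subsection{Relations along a subvariety}

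\begin{lemma}\label{relations}
Let $Y\subset S$ be an irreducible subvariety and let $s$ lie above a general closed point of $Y$. Let $r$ be the rank of the module of those $\mu\in M$ for which $q_s(\mu)=1$ on the completion of $Y$.
\begin{enumerate}
\item If the $\sigma_i|_Y$ satisfy $e$ independent linear relations over $\Z$, then $r\geq eg$.
\item If the geometric generic fibre of $A|_Y$ has an endomorphism $f\notin\Z$, then $r\geq g-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\sigma_a=0$ on $Y$, the pairs $(0,a)$ form a compatible system of sections of the $G_j$ over $Y$. They define $b_a\in T^\sharp$, with image $a$ in $\Z_p^m$, whose torsors are trivial on the completion of $Y$. As $a$ runs through the relations, the $b_a\otimes T$ span a submodule of rank at least $eg$.

(2) The endomorphism $f$ is defined over a finite separable extension of $k(Y)$, hence over the completion of $Y$ at a general point. Let $\alpha$ and $\beta$ be the actions of $f$ and $f^\dagger$ on $V=T\otimes\Q$. Then $r$ is at least the dimension of the span of the elements $\alpha b\cdot c-b\cdot\beta c$ in $\Sym^2V$.

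The maps $\alpha$ and $\beta$ describe the action of $f$ on the \'etale and connected parts of $A_s[p^\infty]$. As $\End(A_s)\otimes\Z_p$ acts faithfully on this group, they are not one and the same scalar. If they are distinct scalars, the span is all of $\Sym^2V$. Otherwise we may assume, by symmetry, that $\alpha b\notin\Q_pb$ for some $b$. The images of our elements in $\Sym^2(V/\Q_pb)$, for this $b$, are the $\alpha b\cdot c$, and they span a space of dimension $g-1$.
\end{proof}

\subsection{Monodromy}

\begin{lemma}\label{monodromy}
If $A\to S$ satisfies $(\mathcal{H})$, the image of every open subgroup of $\Gal(\Omega/F)$ is Zariski dense in $\GL(T\otimes\Q)$.
\end{lemma}

\begin{proof}
This combines three known results. Descend the family to a finite field, and consider the overconvergent $F$-isocrystal given by the first crystalline cohomology of $A$.

By D'Addezio \cite{da1}, the identity component of the geometric monodromy group of a pure compatible system is the same for its $\ell$-adic and its overconvergent members. So the overconvergent monodromy group is $\Sp_{2g}$. By the parabolicity theorem \cite[Theorem 1.1.1]{da2}, the monodromy group of the underlying convergent isocrystal is the stabiliser of the slope filtration in this group. The unit-root part is Lagrangian, so its monodromy group is $\GL_g$. Finally, by Crew \cite[\S\S2--3]{crew}, the monodromy group of the isocrystal underlying a unit-root $F$-isocrystal is, after extension of scalars, the Zariski closure of the image of the geometric fundamental group in the associated $p$-adic representation. Here this representation is dual to $T\otimes\Q$.

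As $\GL_g$ is connected, the density passes to open subgroups.
\end{proof}

\section{A key lemma}\label{key}

Let $C$ be an algebraically closed field with $k\subset C\subset\overline F$. The compositum $\Omega C$ is separable algebraic over $FC$, which is finitely generated over $C$. Hence $\Omega C$ has a finite $p$-basis, and $\bigcap_j(\Omega C)^{p^j}=C$. One should think of $FC$ as the function field of the geometric generic fibre of a fibration of $S$.

The following lemma says that if some $p$-adic units cut out a formal subscheme of unexpectedly large dimension, then a product of their powers is constant along an algebraic fibration. It is a statement of the same kind as those of \cite{kow,green}, and we claim no priority for it. The principle of the proof goes back to Ax \cite{ax}: the coefficients of suitably normalised linear relations are constants.

\begin{lemma}\label{keylemma}
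Let $u_1,\dots,u_r$ be $p$-adic units of $\Omega$, with expansions $U_1,\dots,U_r$. Suppose that the ideal $\mathfrak{a}=(U_1-1,\dots,U_r-1)$ of $\Omega[[h]]$ has height $\rho<r$. Then there are an algebraically closed field $C$, with $k\subset C\subset\overline F$ and $\trdeg_kC\leq\rho$, and a non-zero $a\in\Z_p^r$, such that $u^a=\prod u_i^{a_i}$ is trivial as a $p$-adic unit of $\Omega C$.
\end{lemma}

\begin{proof}
Write $U=(U_1,\dots,U_r)$. There are three steps.

\smallskip
\textbf{1) A formal relation.} We show that $f(U)=0$ for some non-zero $f$ in the ring $\Omega[[y-1]]=\Omega[[y_1-1,\dots,y_r-1]]$.

Put $d=n-\rho$. Choose linear forms $\ell=(\ell_1,\dots,\ell_d)$, with coefficients in $k$, which form a system of parameters of $\Omega[[h]]/\mathfrak{a}$. Parameters are analytically independent, so the following statement holds for $R=\Omega$:
\begin{equation}\label{indep}
\text{if }G\in R[[z_1,\dots,z_d]]\text{ and }G(\ell(h'))\in\sum_i(U_i(h')-1)R[[h']],\text{ then }G=0.
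\end{equation}
It then holds for every $\Omega$-algebra $R$, as one sees by applying $\Omega$-linear forms $R\to\Omega$ to the coefficients.

The homomorphism $\Omega[[y-1,z]]\to\Omega[[h]]$ given by $y\mapsto U$, $z\mapsto\ell$ is finite. Since $r+d>n$, its kernel contains some $\Phi\neq0$. Substituting $h+h'$ for $h$ and using (\ref{cocycle}), we get
$$\Phi\bigl(U(h)U^\theta(h'),\ \ell(h)+\ell(h')\bigr)=0.$$
Hence $\Phi(U(h),\ell(h)+\ell(h'))$ lies in the ideal generated by the $U_i^\theta(h')-1$. Apply (\ref{indep}) to $R=\Omega[[h]]$, made into an $\Omega$-algebra {\it through $\theta$}. We find $\Phi(U(h),\ell(h)+z)=0$, and therefore $\Phi(U(h),z)=0$. Any non-zero coefficient of $\Phi$, viewed as a series in $z$, can be taken for $f$.

\smallskip
\textbf{2) The field $C$.} Let $\cC$ be the $\Omega$-algebra of locally constant functions $\Z_p^r\to\Omega$. By Mahler's theorem, the $\F_p$-valued functions $e_\nu(a)=\prod_i\binom{a_i}{\nu_i}$, for $\nu\in\mathbb{N}^r$, form a basis of $\cC$. Write
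$$U^a=\sum_\nu e_\nu(a)(U-1)^\nu=\sum_\alpha\phi_\alpha(a)h^\alpha,$$
and let $\cV\subset\cC$ be the $\Omega$-span of the functions $\phi_\alpha$. It contains $\phi_0=1$. If $f=\sum f_\nu(y-1)^\nu$ is the series of Step 1, the linear form $e_\nu\mapsto f_\nu$ kills every $\phi_\alpha$. Thus
\begin{equation}\label{proper}
\cV\neq\cC.
\end{equation}

Taking the coefficient of $h'^\alpha$ in (\ref{cocycle}), applied to $u^a$, gives
$$U^a\cdot\theta(\phi_\alpha(a))=\sum_\beta\binom{\alpha+\beta}{\alpha}\phi_{\alpha+\beta}(a)h^\beta .$$
Since $\theta$ is a ring homomorphism, it follows that for every Artinian quotient $R$ of $\Omega[[h]]$,
\begin{equation}\label{stable}
\phi\in\cV\quad\Longrightarrow\quad\bigl(a\mapsto U^a\,\theta(\phi(a))\bigr)\in\cV\otimes_\Omega R.
\end{equation}

Choose a set $I$ of indices such that the $e_\nu$ with $\nu\in I$ give a basis of $\cC/\cV$. Then $\cV$ has a basis made of finite sums
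$$\chi_\lambda=e_\lambda+\sum_{\nu\in I}c_{\lambda\nu}e_\nu\qquad(\lambda\notin I,\ c_{\lambda\nu}\in\Omega).$$
Let $C$ be the algebraic closure in $\overline F$ of the field generated over $k$ by the $c_{\lambda\nu}$. Let $\mathfrak{b}\subset\Omega[[h]]$ be the ideal generated by the $\theta(c_{\lambda\nu})-c_{\lambda\nu}$.

In $R=\Omega[[h]]/(\mathfrak{a}+\m^N)$ we have $U^a=1$ for all $a$. By (\ref{stable}), the function
$$\theta\circ\chi_\lambda-\chi_\lambda=\sum_{\nu\in I}\bigl(\theta(c_{\lambda\nu})-c_{\lambda\nu}\bigr)e_\nu$$
lies in $\cV\otimes R$, so it is zero by the choice of $I$. As $N$ is arbitrary, $\mathfrak{b}\subset\mathfrak{a}$.

Now, if $c_1,\dots,c_n$ is any transcendence basis of $\Omega$ over $k$, the $\theta(c_i)-c_i$ form a system of parameters of $\Omega[[h]]$. Indeed, an equation $P(x_i,c)=0$ gives $P(x_i+h_i,c)\equiv0$ modulo these elements, so each $h_i$ is nilpotent modulo them. Since $\mathfrak{b}$ has height at most $\rho$, at most $\rho$ of the $c_{\lambda\nu}$ can be algebraically independent. This proves $\trdeg_kC\leq\rho$.

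\smallskip
\textbf{3) The exponent $a$.} Take this time $R=\Omega[[h]]/(\mathfrak{b}+\m^N)$, so that $\theta\circ\chi_\lambda=\chi_\lambda$. For each $\Omega$-linear form $\xi$ on $R$, (\ref{stable}) shows that multiplication by the function $a\mapsto\xi(U^a)$ preserves $\cV$.

Suppose that $U^a\not\equiv1\bmod\mathfrak{b}$ for all $a\neq0$. Then these functions, for varying $N$ and $\xi$, separate the points of $\Z_p^r$. The algebra they generate contains the characteristic functions of their level sets, so by compactness it is $\cC$. As $1\in\cV$, we get $\cV=\cC$, contradicting (\ref{proper}).

Hence $U^a\equiv1\bmod\mathfrak{b}$ for some $a\neq0$. Apply (\ref{chain}) with $E=\Omega$ and $E'=\Omega C$. The map $\theta'$ is the identity on the perfect field $C$, so $\psi(\mathfrak{b})=0$. Therefore $u^a$ has expansion $\psi(U^a)=1$ over $\Omega C$, and it is trivial there.
\end{proof}

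\section{Families with full monodromy}\label{proofs}

We keep the notation of Section \ref{serretate}, and assume that $A\to S$ satisfies $(\mathcal{H})$ and that $\sigma_1,\dots,\sigma_m$ are linearly independent. We first show that the fibrations produced by the key lemma cannot exist.

\begin{proposition}\label{injective}
Let $C$ be an algebraically closed field with $k\subset C\subset\overline F$ and $\trdeg_kC<v(A)$. Put $E=\Omega C$. Then $q:M\to\widehat E^\times$ is injective.
\end{proposition}

\begin{proof}
Let $N$ be the kernel; it is saturated in $M$. Choose a transcendence basis of $C/k$ inside $\Omega$, let $F_1$ be the finite extension of $F$ which it generates, and put $\Pi=\Gal(\Omega/F_1)$. Acting on $\overline F$, the group $\Pi$ preserves $C$ and $E$, so it preserves $N$. Put $V=T\otimes\Q$. By Lemma \ref{monodromy}, the image of $\Pi$ is Zariski dense in $\GL(V)$.

We claim that $N\cap\Sym^2T=0$. Otherwise $N\supset\Sym^2T$, because $\Sym^2V$ is irreducible. Let $\theta':E\to E[[z]]$ be a Taylor expansion. Pulling back $A$ along $\theta':F\to\overline F[[z]]$, we get a deformation of $A_{\overline F}$ whose Serre--Tate coordinates are the expansions over $E$ of the $q(b,c)$. These are all equal to $1$, so the deformation is constant. Hence $\theta'$ is the identity on the field of moduli of $A_F$. By (\ref{const}), this field lies in $\bigcap_jE^{p^j}=C$, which contradicts $\trdeg_kC<v(A)$.

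Put $L=F_1C$. It is finitely generated over $C$, and $E/L$ is Galois, with group contained in $\Pi$. The $L/C$-trace of $A$ is zero. Otherwise, $A$ being ordinary, there would be a non-zero $b\in T$ made of $L$-rational points, and (\ref{rational}) would give $b\cdot T\subset N$, against the claim. By the Lang--N\'eron theorem \cite[Chapter 6]{lang}, the group $A(L)$ is therefore finitely generated.

Suppose now that $N\neq0$. By the claim, $N\otimes\Q$ embeds in $\Q_p^m\otimes V$. As $V$ is absolutely irreducible, $N\otimes\Q$ contains a $\Pi$-stable subspace $N'$ which maps isomorphically onto $w\otimes V$, for some non-zero $w\in\Q_p^m$. Choose $b\in T^\sharp\otimes\Q$ above $w$. Then
$$N'=\{b\otimes c+\eta(c):c\in V\}\qquad\text{for some }\eta\in\Hom(V,\Sym^2V).$$
Multiplication gives an injective $\GL(V)$-equivariant map $\iota:V\to\Hom(V,\Sym^2V)$. Changing $b$, we may assume that $\eta$ lies in a $\GL(V)$-stable complement of $\iota(V)$. The stability of $N'$ under $\gamma\in\Pi$ reads
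$$\eta-\gamma\eta=\iota(\gamma b-b),$$
so both sides vanish. Thus $\eta$ is fixed by $\GL(V)$, and looking at scalar matrices we get $\eta=0$. After rescaling, we have found $b\in T^\sharp$, fixed by $\Pi$, with non-zero image $w\in\Z_p^m$, and such that $b\otimes T\subset N$.

Fix $j$ and represent $b$ modulo $p^j$ by a pair $(P,a)$, where $a\equiv w\bmod p^j$ and $p^jP=\sigma_a$. By (\ref{rational}) we have $P\in A(E)$. Since $b$ is fixed by $\Pi$, in fact $P\in A(L)$. So $\sum w_i\sigma_i$ is divisible by every power of $p$ in the finitely generated $\Z_p$-module $A(L)\otimes\Z_p$. It is therefore zero, which contradicts the independence of the $\sigma_i$.
\end{proof}

\begin{corollary}\label{full}
There is a dense open subset $S^\circ\subset S$ such that, for every submodule $M'\subset M$, of rank $r$ say:
\begin{enumerate}
\item the series $U-1$, where $U$ runs through the expansions of the $q(\mu)$ with $\mu\in M'$, generate an ideal of $\Omega[[h]]$ of height at least $\min(r,v(A))$;
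\item for every $s$ above $S^\circ$, the $q_s(\mu)-1$ with $\mu\in M'$ generate an ideal of $R_s$ of height at least $\min(r,v(A))$.
\end{enumerate}
\end{corollary}

\begin{proof}
Passing to a submodule, we may assume $r\leq v(A)$. If the height in (1) were less than $r$, Lemma \ref{keylemma}, applied to a basis of $M'$, would contradict Proposition \ref{injective}. This proves (1). Part (2) follows by applying Lemma \ref{uniform} for each $r\leq v(A)$.
\end{proof}

Theorem \ref{tori} is the case $m=0$ of part (2), applied to the smooth ordinary locus. We turn to the other theorems.

\begin{proof}[Proof of Theorems \ref{ZP} and \ref{spec}]
Shrink $X$ so that it is smooth and all the fibres are ordinary. The data descend to a subfield $k(W)$ of $K$, where $W$ is a variety over $k$. They spread out to an ordinary family over a smooth irreducible $k$-variety $S$, with a morphism $S\to W$ whose generic fibre becomes $X$ over $K$. The natural morphism $X\to S$ is flat. The family over $S$ satisfies $(\mathcal{H})$, since its monodromy contains that of $X$, and it has the same invariant $v=v(A)$. Let $S^\circ$ be given by Corollary \ref{full}, and let $X^\circ$ be its inverse image in $X$.

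Let $Z$ and $Y$ be as in Theorem \ref{ZP}. By flatness, the closure $Y'$ of the image of $Y$ in $S$ is a component of the inverse image of $Z$, and $\codim_SY'=\codim_XY$. Take a smooth closed point of $Y'\cap S^\circ$. By Theorem \ref{ST}, the completion of $Y'$ at this point maps into a formal subtorus of codimension $\codim Z$. Hence
$$\codim_XY\geq\min(\codim Z,v).$$
We also have $\codim_XY\leq\codim Z$, because $\Ag$ is smooth. If this inequality is strict, then $\dim X\geq\codim_XY\geq v$. But $v$ is the dimension of the smallest subvariety of $\Ag$ which is defined over $k$ and contains $X$. So $X$ is defined over $k$ and $Y$ is a point. This proves Theorem \ref{ZP}.

For Theorem \ref{spec}, let $x\in X^\circ(K)$ and let $Y'$ be the closure of its image in $S$. It meets $S^\circ$ and dominates $W$, so $\codim_SY'\leq\dim X<v$. By Corollary \ref{full}, the rank $r$ attached to $Y'$ in Lemma \ref{relations} is at most $\dim X$. The two assertions now follow from the two parts of that lemma.
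\end{proof}

\begin{proof}[Proof of Theorem \ref{AS}]
Let $S$ be the smooth ordinary locus of $Y$, so that $v(A)=n=\dim Y$. Put $d=\dim\mathfrak{W}$ and $r=\codim\mathfrak{T}$. Let $E_0$ be the fraction field of the ring of $\mathfrak{W}$; it contains $F$. Let $E$ be a separable closure of $E_0$ containing $\Omega$. This identifies $T$ with $T_pA_x$. The characters which are trivial on $\mathfrak{T}$ then form a submodule $M'\subset\Sym^2T$ of rank $r$, and $q(M')$ is trivial in $\widehat E^\times$.

We have $[E_0:E_0^p]=p^d$, and $E_0$ is generated over $E_0^p$ by the images of algebraic local coordinates of $\Ag$ at $x$. So $E$ has a $p$-basis $t_1,\dots,t_d$ contained in $F$. For this $p$-basis, the homomorphism $\psi:E[[h]]\to E[[z_1,\dots,z_d]]$ of (\ref{chain}) is surjective, since $z_i=\psi(\theta(t_i)-t_i)$. Its kernel has height $n-d$, and it contains $U-1$ for every expansion $U$ of an element of $q(M')$. Heights are unchanged by the extension from $\Omega[[h]]$ to $E[[h]]$. So Corollary \ref{full}(1) gives $\min(r,n)\leq n-d$. As $d>0$, we conclude that $r\leq n-d$.
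\end{proof}

\section{Examples}

In the first two examples, $p$ is odd.

\subsection{A pencil of hyperelliptic curves}

Let $g\geq2$, and let $f\in K[x]$ be monic and separable of degree $2g$, normalised so that $f(0)=f(1)=0$. For $f(t)\neq0$, let $J_t$ be the Jacobian of the curve
\begin{equation}\label{pencil}
y^2=f(x)(x-t).
\end{equation}
This pencil has monodromy $\Sp_{2g}$ for every $f$ \cite[Theorem 10.1.16]{ks}. The generic hyperelliptic curve is ordinary \cite{gp}, so the pencil is generically ordinary for all $f$ in a dense open set.

\begin{proposition}\label{ex1}
Suppose that the pencil is generically ordinary and that $f\notin k[x]$.
\begin{enumerate}
\item If $g\geq3$, then $\End(J_t)=\Z$ for all but finitely many $t\in K$.
\item Let $a_1,\dots,a_m\in K$ be distinct, with $f(a_i)\neq0$ and $J_{a_i}$ ordinary, and let $P_i$ be a point of (\ref{pencil}) with abscissa $a_i$. For all but finitely many $t\in K$, the classes $\sigma_i$ of the divisors $(P_i)-(\infty)$ are linearly independent in $J_t(K)$.
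\end{enumerate}
\end{proposition}

\begin{proof}
By Torelli's theorem, $t$ and the roots of $f$ are algebraic over the field of moduli of the generic fibre. So $v\geq2$, and Theorem \ref{spec} gives (1).

For (2), we apply the same theorem over the curve with function field $K(t,\sqrt{a_1-t},\dots,\sqrt{a_m-t})$. We must check that the $\sigma_i$ are independent over this field. Changing the sign of the $i$-th square root negates $\sigma_i$ and fixes the others, so it is enough to see that $\sigma_i$ has infinite order. Now $2\sigma_i\neq0$, because $P_i$ is not a Weierstrass point. On the other hand $2\sigma_i$ reduces to $0$ at $t=a_i$. The formal group at this point is a formal torus, which has no non-zero torsion point over a reduced ring of characteristic $p$.
\end{proof}

\subsection{Completely decomposable Jacobians}

\begin{proposition}\label{ex2}
Let $g\geq6$. There is a dense open subset of the moduli space of curves of genus $g$ over $k$ with the following property: every $K$-point of it whose Jacobian is isogenous to a product of elliptic curves is defined over $k$.
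\end{proposition}

\begin{proof}
Let $S$ be the ordinary locus of the moduli space of curves with level structure. Its monodromy contains a subgroup of finite index of the monodromy of a generically ordinary pencil (\ref{pencil}). So the family of Jacobians satisfies $(\mathcal{H})$, with $v=\dim S=3g-3$. Let $S^\circ$ be given by Theorem \ref{tori}.

Let $Y$ be the closure in $S$ of a $K$-point of $S^\circ$ with completely decomposable Jacobian. We may choose the elliptic factors orthogonal to each other for the polarisation. The relation $q(fb,c)=q(b,f^\dagger c)$, applied to multiples of the projectors, shows that $q$ is diagonal on the completion of $Y$ at a general closed point. This completion therefore maps into a subtorus of codimension $g(g-1)/2\geq3g-3$. By Theorem \ref{tori}, $Y$ is a closed point.
\end{proof}

\subsection{A product}

Theorem \ref{ZP} does not extend word for word to Shimura varieties which are products. Let $g\geq2$ and let $D\subset\Ag$ be a curve in the ordinary locus, defined over $\F_{p^e}$. For each $j\geq1$, the graph of the $p^{ej}$-power Frobenius of $D$ is a curve in $D\times D$. It lies in the reduction of a Hecke correspondence, which has codimension $g(g+1)/2\geq3$ in $\Ag\times\Ag$. These curves are atypical and Zariski dense in $D\times D$. Here Proposition \ref{injective} fails: the Serre--Tate coordinates of each factor are constant along the fibres of the corresponding projection.

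\end{document}
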